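\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title[Uniform Sobolev inequalities for magnetic operators]{Uniform Sobolev inequalities for magnetic Schr\"odinger operators with fields in critical Lebesgue spaces}
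\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the uniform Sobolev inequality of Kenig, Ruiz and Sogge for every magnetic Laplacian on $\R^3$ or $\R^4$ whose field lies in the scale invariant space $L^{n/2}$. No smallness, smoothness, pointwise decay or spectral hypothesis is needed, and the statement is false for $n\geq5$. Away from the real axis an arbitrary bounded field may be added. For $2\le n\le 4$ we also prove a limiting absorption principle, and absolute continuity of the positive spectrum, for magnetic and electric fields in $L^{(n+2)/3}$. As an application, we locate the eigenvalues created by complex potentials.
\end{abstract}

\maketitle

\section{Introduction}

The uniform Sobolev inequality of Kenig, Ruiz and Sogge \cite{KRS},
\begin{equation}\label{KRS}
\|u\|_{L^{2n/(n-2)}(\R^n)}\leq C\|(-\Delta-z)u\|_{L^{2n/(n+2)}(\R^n)},\qquad z\in\C,\quad n\geq3,
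\end{equation}
is the basic resolvent estimate that is invariant under both translations and dilations. Estimates of this kind allow one to treat electric potentials under integrability hypotheses alone. See \cite{GS,IS} for the limiting absorption principle, \cite{IJ,KT} for embedded eigenvalues, and \cite{Mi} for the extension of \eqref{KRS} to potentials in $L^{n/2}$.

A vector potential is a first order perturbation, and it has usually been handled in weighted $L^2$ spaces. For estimates up to the spectrum this leads to short range conditions \cite{IS,Ga,DY}. The most complete $L^p$ estimates, due to D'Ancona and Yin \cite{DY}, require pointwise decay and lose a power of $|z|$ at high or at low energy.

At a fixed distance from the real axis, Cuenin and Kenig \cite{CK} allow unbounded vector potentials. Their background field is smooth with decaying derivatives, and the rough part of the vector potential is small and of short range. They draw attention to the lack of results between the rough decaying case and the smooth unbounded one.

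The gauge invariant quantity that scales like an electric potential is the magnetic field $B$. We show that for $n=3,4$ the condition $B\in L^{n/2}$ alone gives \eqref{KRS} for the magnetic Laplacian, and that $B\in L^{n/2}+L^\infty$ suffices at a fixed distance from the real axis.

The proof does not compare the operator with $-\Delta$. We bound $|u|^2$ by the $L^1$ norm of the force acting on $u$, using the fact that the planar projections of the stress tensor have nonnegative determinant. This is a stationary counterpart of the interaction Morawetz estimates \cite{CKSTT,CGT,PlV}, and it is related to Serre's compensated integrability \cite{Se}. A time dependent magnetic version, under decay assumptions, is in \cite{CCL}. We also use Morawetz multipliers for the Helmholtz equation in the manner of \cite{PV,BFRV}. For large fields we must exclude embedded eigenvalues. The criteria of \cite{KT,AHK} do not cover our class. We use a Carleman weight that levels off at infinity, an idea from \cite{KT}, together with a lemma of Wolff \cite{Wo}.

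Section \ref{s:main} contains the assumptions and the results. The a priori estimate is proved in Section \ref{s:apriori} and applied to small fields and to unbounded backgrounds in Section \ref{s:small}. Section \ref{s:decay} excludes rapidly decaying solutions, and Section \ref{s:large} completes the proofs for large fields. Complex potentials are treated in Section \ref{s:complex}, and the counterexamples are in the appendix.\\

\underline{\bf Notation}
\begin{itemize}
\item $\langle x\rangle=(1+|x|^2)^{1/2}$, $\hat x=x/|x|$, and $x=(x_1,x')$.
\item $D=\nabla+\I A$. Repeated indices are summed, and $M:N=M_{jk}N_{jk}$.
\item $\|\cdot\|_s$ is the norm of $L^s(\R^n)$, and $\|\cdot\|=\|\cdot\|_2$.
\item $s'$ is the dual exponent and $s^*=ns/(n-s)$, with $2^*=\infty$ if $n=2$.
\item $\cB(x,R)$ is a ball, and $[u](x)=\|u\|_{L^2(\cB(x,2))}$. Note that $\|[u]\|_t\lesssim\|[u]\|_s$ for $s\le t$, and that $\|[u]\|_2=c\|u\|$.
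\item $a\lesssim b$ means $a\le Cb$, where $C$ depends only on $n$ and the exponents unless we say otherwise.
\end{itemize}

\section{Assumptions and main results}\label{s:main}

Let $A\in L^2_{\rm loc}(\R^n,\R^n)$, and let $B_{jk}=\partial_jA_k-\partial_kA_j$ in the sense of distributions. We consider
\[
P_A=(-\I\nabla+A)^2,\qquad P=P_A+V,
\]
where $P_A$ is the selfadjoint operator of the form $\|Du\|^2$ on $\{u\in L^2:Du\in L^2\}$. We use freely the diamagnetic inequalities $|\nabla|u||\le|Du|$ and $|(P_A+1)^{-1}f|\le(1-\Delta)^{-1}|f|$; see \cite{Si}. Our main result is the following.

\begin{theorem}\label{t:KRS}
Let $n\in\{3,4\}$ and $B\in L^{n/2}(\R^n)$. There is a constant $C$, depending on $B$, such that
\begin{equation}\label{main}
\|(P_A-z)^{-1}f\|_{2n/(n-2)}\leq C\|f\|_{2n/(n+2)}\qquad\text{for all } z\in\C\setminus[0,\infty).
\end{equation}
If $\|B\|_{n/2}$ is sufficiently small, then $C$ depends only on $n$.
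\end{theorem}

\begin{theorem}\label{t:background}
Let $n\in\{3,4\}$ and $B\in L^{n/2}(\R^n)+L^\infty(\R^n)$. There is a constant $C$, depending on $B$, such that
\[
\|(P_A-z)^{-1}f\|_{2n/(n-2)}\leq C(1+|\im z|^{-1})\|f\|_{2n/(n+2)}\qquad\text{for all } z\in\C\setminus\R.
\]
\end{theorem}

If we stay away from zero energy, the fields may decay more slowly. Put
\[
p=\frac{n+2}{3},\qquad q=\frac{2(n+2)}{n-1},\qquad\text{so that}\quad \frac1p+\frac2q=1.
\]
Let $r_0=4/3,\ 3/2,\ 2$ for $n=2,3,4$, respectively.

\medskip
\underline{\bf Assumptions on the fields} Let $n\in\{2,3,4\}$ and $r_0\le r\le p$.
\begin{enumerate}
\item[(A1)] $B\in L^r(\R^n)$.
\item[(A2)] $V\in L^{r^*}(\R^n,\R)$ and $\nabla V\in L^r(\R^n)$.
\end{enumerate}
Here $n\le r^*\le4$, and $V$ is infinitesimally bounded relative to $P_A$.

\begin{theorem}\label{t:LAP}
Assume (A1)--(A2). Let $\lambda_0>0$, and let $s\in[q,2^*]$ be finite. Then
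\[
\|(P-z)^{-1}f\|_{s}\leq C|z|^{n(\frac12-\frac1s)-1}\|f\|_{s'}\qquad\text{if }\re z\ge\lambda_0,\quad 0<|\im z|\le\re z,
\]
where $C$ is independent of $z$ and $f$. The spectrum of $P$ in $(0,\infty)$ is purely absolutely continuous.
\end{theorem}

\begin{theorem}\label{t:sharp}
Let $n\ge2$ and $\eta>0$.
\begin{itemize}
\item[i)] If $2\le s<\infty$ and $r>(n-1)s/6$, there is a smooth bounded $A$ with $\|B\|_r\le\eta$ such that $\|(P_A-1-\I\epsilon)^{-1}\|_{L^{s'}\to L^s}$ is unbounded as $\epsilon\to0$.
\item[ii)] If $r>p$, there is a smooth real $V$ tending to zero at infinity, with $\|\nabla V\|_r\le\eta$, such that $1$ is an eigenvalue of $-\Delta+V$.
\end{itemize}
\end{theorem}

\begin{remark}
Part i) with $s=2^*$ and $r=n/2$ shows that Theorem \ref{t:KRS} fails in every dimension $n\ge5$, even for small fields. Part i) with $s=q$, and part ii), show that $p$ cannot be increased in Theorem \ref{t:LAP}. We do not know whether Theorem \ref{t:LAP} has an analogue with $r=p$ for $n\geq5$.
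\end{remark}

\begin{remark}
For $n=1$ the condition $\nabla V\in L^p$ becomes Weidmann's condition $V'\in L^1$ \cite{We}. For $n=3$ it admits long range potentials in $L^{15/4}$, whereas the threshold without a condition on the gradient is $L^2$ \cite{IJ,IS,KT}. The exponent $q$ also appears in the study of spectral clusters for Lipschitz metrics \cite{KST}.
\end{remark}

\begin{remark}
Theorem \ref{t:background} covers all vector potentials admitted in the background operator of \cite{CK}, with no condition on the derivatives of $B$. It does not cover the quadratic electric potentials or the smoothing estimate of that paper.
\end{remark}

\section{An a priori estimate for the stress tensor}\label{s:apriori}

From now on $n\in\{2,3,4\}$, $r_0\le r\le p$, and $\eta$ is a small constant. Given $u$ and a real number $\lambda$, we set
\begin{gather*}
f=(P-\lambda)u,\qquad\rho=|u|^2,\qquad M_{jk}=\re(D_ju\,\overline{D_ku}),\qquad J=\im(\bar uDu),\\
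F_k=B_{jk}J_j-\tfrac12\rho\,\partial_kV-\re(f\,\overline{D_ku}).
\end{gather*}
The matrix $M$ is symmetric and nonnegative. Let $s_1=\infty$ for $n\le3$ and $s_1=8$ for $n=4$, and let $s_2=2n/(n-1)$. Then $1/r_0+1/s_1+1/s_2=1$.

\begin{lemma}\label{l:local}
Let $\cB=\cB(x,2)$, $\cB'=\cB(x,1)$ and $|\lambda|\le2$. Assume that $\|B\|_{L^{r_0}(\cB)}+\|V\|_{W^{1,r_0}(\cB)}\lesssim\eta$ and that $u,Du,f\in L^2(\cB)$. Then
\begin{gather}
\int_{\cB'}|Du|^2\lesssim\int_{\cB}(|u|^2+|u||f|),\label{cacc}\\
\|u\|_{L^{s_1}(\cB')}+\|Du\|_{L^{s_2}(\cB')}\lesssim[u](x)+[f](x).\label{ell}
\end{gather}
Moreover, in the sense of distributions on $\cB'$,
\begin{align}
\dv M&=\tfrac14\nabla\Delta\rho+\tfrac12\nabla\re(\bar uf)+F,\label{div}\\
\tr M&=(\lambda-V)\rho+\tfrac12\Delta\rho+\re(\bar uf).\label{trace}
\end{align}
\end{lemma}

\begin{proof}
On a ball of radius comparable to one, the Sobolev and diamagnetic inequalities give
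\begin{equation}\label{Vsob}
\|Vu\|_{L^2}\lesssim\|V\|_{L^{r_0^*}}(\|u\|_{L^2}+\|Du\|_{L^2}).
\end{equation}
Testing the equation against $\zeta^2\bar u$, with a cutoff $\zeta$, yields \eqref{cacc}, also on slightly larger balls than $\cB'$. Hence $w=\zeta u$, with $\zeta=1$ on $\cB'$, satisfies $-D^2w=g$ and $\|g\|\lesssim[u](x)+[f](x)$. Since $|w|\le(1-\Delta)^{-1}|g+w|$ and $H^2\subset L^{s_1}$, we obtain the first half of \eqref{ell}.

All the assertions are gauge invariant. By the Poincar\'e lemma in Sobolev spaces \cite{CM}, we may therefore assume that $\|A\|_{W^{1,r_0}(\cB)}\lesssim\eta$. Then $w\in H^1_0(\cB)$ and
\[
-\Delta w-2\I A\cdot\nabla w=g+\I(\dv A)w-|A|^2w\in L^{s_2'}.
\]
The map $w\mapsto\Delta_{\rm Dir}^{-1}(A\cdot\nabla w)$ has norm $O(\eta)$ both on $H^1_0$ and on $W^{2,s_2'}\cap W^{1,s_2'}_0$. Thus $\|w\|_{W^{2,s_2'}}\lesssim[u](x)+[f](x)$. This bounds $\nabla w$ in $L^{s_2}$, and $Aw\in L^{s_2}$ by H\"older's inequality. So \eqref{ell} holds.

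For smooth $A$ and $w$, the relation $[D_j,D_k]=\I B_{jk}$ gives
\[
\partial_jM_{jk}-\tfrac12\partial_k\tr M=\re(D^2w\,\overline{D_kw})+B_{jk}J_j,\qquad
\tr M=\tfrac12\Delta\rho-\re(\bar wD^2w),
\]
where $M,J,\rho$ are formed with $w$. If we mollify $A$ and $w$, then $Dw$ converges in $L^{s_2}$, while $D^2w$ and $Bw$ converge in $L^{s_2'}$. So these identities persist. Substituting $-D^2u=(\lambda-V)u+f$ gives \eqref{div} and \eqref{trace}.
\end{proof}

Estimate \eqref{cacc} does not involve $B$. It holds for every $V$ satisfying (A2) and for complex $\lambda$ in a bounded set, with a constant depending on these data.

Suppose that the hypothesis of the lemma holds on every ball and that $u\in\dom(P)$. Integrating \eqref{ell} in $x$, we get for every $G\ge0$
\begin{equation}\label{holder}
\begin{split}
\int G|u|(|u|+|Du|)&\lesssim\int\|G\|_{L^{r_0}(\cB(x,1))}\big([u]+[f]\big)^2dx\\
&\lesssim\|G\|_r\big(\|[u]\|_q^2+\|f\|^2\big).
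\end{split}
\end{equation}
The first inequality shows that $F\in L^1$. If $a$ is smooth and its derivatives of orders one to four are bounded, then \eqref{div} gives the virial identity
\begin{equation}\label{virial}
\int\nabla^2a:M=\frac14\int\rho\,\Delta^2a+\frac12\int\re(\bar uf)\Delta a-\int\nabla a\cdot F.
\end{equation}

Our estimates involve the norms
\[
\|u\|_X=\|[u]\|_q+\sup_{y\in\R^n,\,R\ge1}R^{-1/2}\|u\|_{L^2(\cB(y,R))},\qquad\|g\|_Y=\|[g]\|_{q'}.
\]
They satisfy $\|u\|_X\lesssim\|u\|\lesssim\|u\|_Y$.

\begin{proposition}[Force estimate]\label{p:force}
Assume (A2), $\|\nabla V\|_r\lesssim\eta$ and $\sup_x\|B\|_{L^{r_0}(\cB(x,2))}\lesssim\eta$. Then, for $\lambda\in[1/2,2]$ and $u\in\dom(P)$,
\[
\|u\|_X^2\lesssim\cE:=\int\Big(|B||u||Du|+|\nabla V||u|^2+|f|(|u|+|Du|)\Big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: The Morrey norm.} Let $a=(R^2+|x-y|^2)^{1/2}$ and $w=R^2a^{-3}$. Then $\nabla^2a\ge wI$ and $|\Delta^2a|+|\Delta w|\lesssim R^{-2}w$. By \eqref{virial},
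\[
\int w|Du|^2\lesssim R^{-2}\int w\rho+\cE.
\]
By \eqref{trace} and \eqref{Vsob},
\[
\int w\rho\lesssim\int w|Du|^2+(R^{-2}+\eta)\int w\rho+\cE.
\]
Thus $\int w\rho\lesssim\cE$ once $R$ exceeds an absolute constant. It follows that
\begin{equation}\label{morrey}
\cM:=\sup_{y,\,R\ge1}R^{-1}\int_{\cB(y,R)}\rho\lesssim\cE,\qquad\sup_y\int\langle x-y\rangle^{-3}\rho(x)\,dx\lesssim\cE.
\end{equation}

\emph{Step 2: A bounded vector field.} Fix a Schwartz function $\phi\ge0$ that is positive on $\overline{\cB(0,2)}$ and has Fourier transform supported in $|\xi|\le1$. Put
\begin{gather*}
\tilde\rho=\phi*\rho,\qquad\tilde M=\phi*M,\qquad\tilde F=\phi*\big(F+\tfrac12\nabla\re(\bar uf)\big),\\
e=\phi*\big(\re(\bar uf)-V\rho\big),\qquad M^\sharp=(\tr\tilde M)I-\tilde M.
\end{gather*}
Then $\tilde M\ge0$, $\|\tilde F\|_1\lesssim\cE$, and
\begin{equation}\label{system}
\dv\tilde M=\tfrac14\nabla\Delta\tilde\rho+\tilde F,\qquad\tr\tilde M=\lambda\tilde\rho+\tfrac12\Delta\tilde\rho+e.
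\end{equation}
Let $\Theta$ be a vector field that is homogeneous of degree zero and smooth away from the origin. Then $|\Theta*\nabla\Delta\phi|\lesssim\langle x\rangle^{-3}$, so \eqref{system} and \eqref{morrey} give
\begin{equation}\label{theta}
\Big|\int\tilde M(y+x):\nabla\Theta(x)\,dx\Big|\lesssim\cE\qquad\text{for all }y.
\end{equation}
For a unit vector $\nu$ and $\Theta=(\nu\cdot\hat x)\hat x$, direct differentiation shows that
\[
\nu\cdot M^\sharp\frac{x}{|x|^2}=2(\nu\cdot\hat x)\,\tilde M:\nabla^2|x|-\tilde M:\nabla\Theta.
\]
The function $\tilde M:\nabla^2|x|$ is nonnegative, and its integral is bounded by \eqref{theta} applied to the field $\hat x$. Consequently
\begin{equation}\label{Z}
Z(y):=\int M^\sharp(y+x)\frac{x}{|x|^2}\,dx\quad\text{satisfies}\quad\|Z\|_\infty\lesssim\cE.
\end{equation}
The kernels $\nabla|\nabla|^{2-n}\phi=c\,(x|x|^{-2})*\Delta\phi$ and $|\nabla|^{4-n}\phi$ are also $O(\langle x\rangle^{-3})$. Hence
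\begin{equation}\label{linfty}
\|\nabla|\nabla|^{2-n}\tilde\rho\|_\infty+\||\nabla|^{4-n}\tilde\rho\|_\infty\lesssim\cE.
\end{equation}

\emph{Step 3: Positivity of planar determinants.} In this step hats denote the Fourier transforms of the mollified quantities. Let $\Pi$ be a two-dimensional subspace. Restrict the quadratic form $\tilde M$ to $\Pi$ and integrate it over the translates of $\Pi^\perp$. The result is a nonnegative $2\times2$ matrix function on $\Pi$, so its determinant has nonnegative integral. By Plancherel's theorem,
\[
\int_\Pi\Big(\re\big(\widehat M(\omega,\omega)\overline{\widehat M(\omega',\omega')}\big)-|\widehat M(\omega,\omega')|^2\Big)d\xi\ge0.
\]
The integrand does not depend on the orthonormal basis $\omega,\omega'$ of $\Pi$, and we take $\omega=\xi/|\xi|$. Averaging over $\Pi$ produces the measure $c|\xi|^{2-n}d\xi$ on $\R^n$, together with an average over $\omega'\perp\xi$. The latter average of the integrand is $(n-1)^{-1}\big(\re(\widehat M(\omega,\omega)\overline{\tr\widehat M})-|\widehat M\omega|^2\big)$. Therefore
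\begin{equation}\label{pos}
\re\int_{\R^n}|\xi|^{-n}\,\widehat M\xi\cdot\overline{\widehat{M^\sharp}\xi}\,d\xi\ge0.
\end{equation}
By \eqref{system},
\[
\widehat M\xi=-\tfrac14|\xi|^2\xi\widehat\rho-\I\widehat F,\qquad
\xi\cdot\widehat{M^\sharp}\xi=|\xi|^2\big(\lambda-\tfrac14|\xi|^2\big)\widehat\rho+|\xi|^2\widehat e+\I\xi\cdot\widehat F.
\]
We insert these into \eqref{pos}. Since $\lambda-|\xi|^2/4\ge1/4$ on the support of $\widehat\rho$, and since $\xi|\xi|^{-n}$ is a multiple of the Fourier transform of $x|x|^{-2}$, we obtain
\[
H^2:=\int|\xi|^{4-n}|\widehat\rho|^2\lesssim\Big|\int\tilde F\cdot Z\Big|+\Big|\int\tilde F\cdot\nabla|\nabla|^{2-n}\tilde\rho\Big|+\Big|\int e\,|\nabla|^{4-n}\tilde\rho\Big|.
\]
We have $\||\nabla|^{4-n}\tilde\rho\|\lesssim H$. So \eqref{Z} and \eqref{linfty} give $H^2\lesssim\cE^2+H\|\phi*(V\rho)\|$. The function $\|V\|_{L^{r^*}(\cB(x,1))}$ has norm $O(\eta)$ in $L^4\cap L^\infty$. By \eqref{Vsob} and \eqref{cacc}, $\|\phi*(V\rho)\|\lesssim\eta\|[u]\|_8^2+\cE$. As $q\le8$, we conclude that
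\begin{equation}\label{H}
H\lesssim\cE+\eta\|u\|_X^2.
\end{equation}

\emph{Step 4: Interpolation.} We argue as in the refined Sobolev inequality of \cite{GMO}. For every $\mu>0$, the smooth truncation of $\tilde\rho$ to frequencies $|\xi|\lesssim\mu$ is bounded by $C\cM\mu^{n-1}$. Choose $\mu$ so that this equals $t/2$. Chebyshev's inequality then gives
\[
|\{\tilde\rho>t\}|\lesssim t^{-2}\int_{\cM|\xi|^{n-1}\ge ct}|\widehat\rho|^2.
\]
For $n\le3$ we integrate against $t^{q/2-1}dt$ and use $(n-1)(q/2-2)=4-n>0$. This yields $\|\tilde\rho\|_{q/2}^{q/2}\lesssim\cM^{q/2-2}H^2$. For $n=4$ the same inequality is Plancherel's theorem. Since $[u]^2\lesssim\tilde\rho$, estimates \eqref{morrey} and \eqref{H} give $\|u\|_X^2\lesssim\cE+\eta\|u\|_X^2$, and the last term can be absorbed.
\end{proof}

We write
\[
N(u,f)=\int[f]\big([u]+[f]\big)dx\lesssim\|f\|(\|u\|+\|f\|).
\]

\begin{corollary}\label{c:apriori}
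Assume (A2) and $\|\nabla V\|_r\le\eta$. Let $B=B_1+B_2+B_3$, where
\[
\|B_1\|_r\le\eta,\qquad|B_2|\le\eta R^{-1}\mathbf 1_{\cB(0,R)}\ \text{ for some }R\ge1,\qquad\beta:=\|B_3\|_\infty\le\eta.
\]
Then $\|u\|_X^2\lesssim N(u,f)+\beta\|u\|^2$ for $\lambda\in[1/2,2]$ and $u\in\dom(P)$.
\end{corollary}

\begin{proof}
The contributions of $B_1$ and $\nabla V$ to $\cE$ are $O(\eta\|u\|_X^2+\|f\|^2)$ by \eqref{holder}. So is that of $B_2$, by \eqref{cacc} and the Morrey part of the norm of $X$. By \eqref{cacc}, the remaining terms are $O(\beta\|u\|^2+N(u,f))$. Now use Proposition \ref{p:force}.
\end{proof}

\section{Small fields and unbounded backgrounds}\label{s:small}

Let $z=\lambda+\I\epsilon$ with $0<|\epsilon|\le2$, and let $(P-z)u=g\in Y$. Then $f=g+\I\epsilon u$. Taking imaginary parts gives $|\epsilon|\|u\|^2\lesssim\|g\|_Y\|u\|_X$, and hence
\begin{equation}\label{Nbound}
N(u,f)\lesssim\|g\|_Y\|u\|_X+\|g\|_Y^2.
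\end{equation}
Under the hypotheses of Corollary \ref{c:apriori} it follows that
\begin{equation}\label{YX}
\|(P-z)^{-1}\|_{Y\to X}\lesssim1+\beta/|\epsilon|,\qquad\lambda\in[1/2,2].
\end{equation}

\begin{lemma}\label{l:transfer}
Assume (A2), and let $s\in[q,2^*]$ be finite. For $z$ in a bounded subset of $\C\setminus\R$,
\[
\|(P-z)^{-1}\|_{L^{s'}\to L^s}\le C\big(1+\|(P-z)^{-1}\|_{Y\to X}\big).
\]
The constant is independent of $A$, and it is independent of $V$ if $\|\nabla V\|_r\le\eta$.
\end{lemma}

\begin{proof}
Let $f\in L^2\cap L^{s'}$, $w=(P_A+1)^{-1}f$ and $g=(V-z-1)w$. Then $|w|\le w_0:=(1-\Delta)^{-1}|f|$, and $\|w_0\|_{W^{2,s'}}\lesssim\|f\|_{s'}$. The space $W^{2,s'}$ embeds in $L^s$, and locally in $H^1$. Thus $\|w\|_s\lesssim\|f\|_{s'}$ and $[g](x)\le C\|w_0\|_{W^{2,s'}(\cB(x,2))}$. Since $s'\le q'$, we get $\|g\|_Y\le C\|f\|_{s'}$. Finally, $(P-z)^{-1}f=w-u$ with $u=(P-z)^{-1}g$. By \eqref{cacc} and Sobolev embedding, $\|u\|_s\le C(\|[u]\|_s+\|[g]\|_s)\le C(\|u\|_X+\|g\|_Y)$.
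\end{proof}

For $\lambda>0$, a dilation transforms $P$ into $\lambda P^\lambda$, where $P^\lambda$ has the data
\[
B^\lambda(x)=\lambda^{-1}B(\lambda^{-1/2}x),\qquad V^\lambda(x)=\lambda^{-1}V(\lambda^{-1/2}x).
\]
We have
\begin{equation}\label{scaling}
\|B^\lambda\|_r=\lambda^{\frac n{2r}-1}\|B\|_r,\qquad\|\nabla V^\lambda\|_r=\lambda^{\frac n{2r}-\frac32}\|\nabla V\|_r.
\end{equation}
For $n\ge3$, the inequality $\|u\|_{2^*}\lesssim\|Du\|$ and the spectral theorem give
\begin{equation}\label{trivial}
\|(P_A-z)^{-1}\|_{L^{(2^*)'}\to L^{2^*}}\lesssim\sup_{t\ge0}\frac t{|t-z|}.
\end{equation}
The right side is at most $1$ if $\re z\le0$, and at most $1+\re z/|\im z|$ otherwise.

\begin{proof}[Proof of Theorem \ref{t:background}, and of Theorem \ref{t:KRS} for small fields]
Take $r=n/2$ and $s=2^*$. Write $B=B_1+B_3$ with $\|B_1\|_{n/2}\le\eta$ and $B_3\in L^\infty$. By \eqref{trivial}, we may assume that $\lambda=\re z\ge\|B_3\|_\infty/\eta$ and $0<|\im z|\le\lambda$. Apply \eqref{YX} and Lemma \ref{l:transfer} to $P_A^\lambda$ at the point $z/\lambda$. There $\beta/|\epsilon|=\|B_3\|_\infty/|\im z|$. The norm from $L^{(2^*)'}$ to $L^{2^*}$ is scale invariant, so it is $O(1+\|B_3\|_\infty/|\im z|)$. If $\|B\|_{n/2}\le\eta$, we may take $B_3=0$.
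\end{proof}

\section{Rapidly decaying solutions}\label{s:decay}

In this section and the next we assume (A1)--(A2). After a gauge transformation \cite{Le}, we have $\dv A=0$, $A\in L^{r^*}$ and $\nabla A\in L^r$. By density,
\begin{equation}\label{split}
A=A_1+A_2,\quad V=V_1+V_2,\quad\|dA_1\|_r+\|\nabla V_1\|_r\le\eta,\quad A_2,V_2\in C_c^\infty.
\end{equation}
Let $P_1$ be the operator with potentials $A_1,V_1$. It has the same domain as $P$ and agrees with $P$ outside a compact set. We write $\cF=|B|+|\nabla V|$.

\begin{theorem}\label{t:unique}
If $u\in H^1_{\rm loc}$, $Pu=u$, and $\langle x\rangle^mu\in L^2$ for all $m$, then $u=0$.
\end{theorem}

We use two results of Wolff \cite{Wo}. The first is his unique continuation theorem. Let $d\ge3$, and let $u\in W^{2,2d/(d+2)}_{\rm loc}(\R^d)$ satisfy $|\Delta u|\le W_0|u|+W_1|\nabla u|$ with $W_0\in L^{d/2}_{\rm loc}$ and $W_1\in L^d_{\rm loc}$. If $u$ vanishes on an open set, then $u=0$. The second is \cite[Lemma 1]{Wo}, which is also stated in \cite[Lemma 2.1]{CET}.

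\begin{lemma}[Wolff]\label{l:wolff}
Let $\mu\neq0$ be a finite positive measure with compact support in $\R^n$, let $d\mu_k=\e^{2k\cdot y}d\mu$, and let $\mathcal C\subset\R^n$ be a closed ball. There are points $k_j\in\mathcal C$ and disjoint convex sets $E_j$ such that
\[
\mu_{k_j}\big(\R^n\setminus(1+T)E_j\big)\le\tfrac12\e^{-T/C_n}\mu_{k_j}(\R^n)\quad(T\ge0),\qquad\sum_j|E_j|^{-1}\ge C_n^{-1}|\mathcal C|.
\]
Here $(1+T)E_j$ is the dilate of $E_j$ about its barycenter.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:unique}]
We have $|\Delta u|\le2|A||\nabla u|+(|A|^2+|V|+1)|u|$. By Wolff's theorem it suffices to show that $u$ has compact support. (For $n=2$ add a dummy variable and use $A,V\in L^4$.) Suppose that the support is unbounded.

We first fix a small constant $\delta$, then a large constant $K\ge\delta^{-2}$, and then $\eta\le\delta$ in \eqref{split}. They depend only on $n$ and $r$. Implicit constants are independent of $\delta$ and $K$ unless a subscript indicates otherwise. The plan is to find a box on which $\cF$ cannot be small, and to place this box where $\cF$ is small.

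\emph{Step 1: A radial weight.} Given a large $R$, define $\tau=\tau(t)>0$ for $t>0$ by
\[
t=\frac R{1+\tau^2}+\frac K\tau,
\]
and put
\begin{gather*}
\Psi(t)=\int_1^t\tau,\qquad\Lambda=(1+\tau^2)^{1/2},\qquad L=\frac{2R\tau^2}{\Lambda^4}+\frac K\tau,\\
h=\tau L,\qquad\vartheta=(L/t)^{1/2}.
\end{gather*}
Differentiation gives $\tau'=-\tau/L$ and $|L'|\le2$. Clearly $h\ge K$ and $\vartheta^2\le2$, and $\e^{\Psi(t)}=O(t^K)$ as $t\to\infty$. For $t\ge1$ and large $R$ we also have
\begin{equation}\label{param}
\tau^2/\Lambda^2\le\tfrac34\vartheta^2,\qquad\vartheta\le2\tau/\Lambda\quad\text{if }h\ge2K.
\end{equation}
Indeed, $t\tau^2/\Lambda^2=R\tau^2/\Lambda^4+K\tau/\Lambda^2$. The last term is at most $K/(2\tau)$ if $\tau\le1$, and at most $R\tau^2/(2\Lambda^4)$ if $1\le\tau\le R/(4K)$. This covers all $t\ge1$. If $h\ge2K$, then $L\le4R\tau^2/\Lambda^4\le4t\tau^2/\Lambda^2$.

Given $x_0$ with $|x_0|=t\ge1$, rotate so that $x_0=te_1$, and introduce coordinates $y$ by
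\[
x=x_0+(Ly_1,\vartheta^{-1}Ly').
\]
Here the parameters are evaluated at $t$. Let $\Omega(x_0,\delta)=\{|y|\le\delta\}$. On this box $|x|=t+L(y_1+\frac12|y'|^2+O(|y|^3))$, and therefore
\begin{equation}\label{taylor}
\Psi(|x|)-\Psi(t)=h\big(\varphi_0(y)+O(|y|^3)\big),\qquad\varphi_0=y_1-\tfrac12y_1^2+\tfrac12|y'|^2.
\end{equation}
On the box the parameters vary by bounded factors, and $\hat x=e_1+O(\delta\vartheta)$. It follows that $\Omega(x_0,\delta)$ is covered by $O(1)$ boxes $\Omega(x_1,\delta/4)$ with $x_1\in\Omega(x_0,\delta)$.

\emph{Step 2: Choice of the box.} With the parameters evaluated at $|x|$, the function
\[
U=\e^{2\Psi}\big(\Lambda^2|u|^2+|Du|^2+\vartheta^{-2}|\hat x\cdot Du|^2\big)
\]
is integrable on $|x|\ge1/2$, by \eqref{cacc}. Choose $x_0$, with $|x_0|\geq1$, for which $\int_{\Omega(x_0,\delta/4)}U$ is at least half of its supremum.

Let $R_1\geq 4$ be so large that $P=P_1$ on $|x|\ge R_1/2$. On compact subsets of $(0,\infty)$ we have $\tau\sim(R/t)^{1/2}$ and $\vartheta\sim1$ for large $R$. Hence $\Psi(3R_1)-\Psi(2R_1)\ge cR^{1/2}$. Boxes with centers in $|x|\le R_1$ have $U$-mass $O(R\e^{2\Psi(2R_1)})$. A box around a fixed point of the support of $u$ in $|x|\ge6R_1$ has mass at least $c\e^{2\Psi(3R_1)}$. So $|x_0|\ge R_1$ if $R$ is large enough. Put $\Omega=\Omega(x_0,\delta)$ and freeze the parameters at $t=|x_0|$. We claim that
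\begin{equation}\label{claim}
\|\cF\|_{L^r(\Omega)}\ge c_0\vartheta,\qquad c_0=c_0(n,r)>0.
\end{equation}

To prove this, replace $P$ by $P_1$ and dilate by the factor $\Lambda$. The norms of the fields do not increase, by \eqref{scaling}. The quantities $h,\vartheta,y$ are unchanged, and we write $\tau,L$ for $\tau/\Lambda,\Lambda L$. We now have $(P-\lambda)u=0$ on $\Omega$, and
\[
\lambda+\tau^2=1,\qquad\tau L=h\ge K,\qquad\tau^2\le\tfrac34\vartheta^2,\qquad\vartheta\le2\tau\ \text{ if }h\ge2K.
\]
Set $\cD=(D_1,\vartheta D')$. For every function $a$ we have $\nabla a\cdot D=L^{-1}\nabla_ya\cdot\cD$. The choice of $x_0$, the covering property and \eqref{taylor} give
\begin{equation}\label{contact}
\begin{split}
0&<\int_{|y|\le\delta}\e^{2h\varphi_0}(|\cD u|^2+\vartheta^2|u|^2)\\
&\lesssim\e^{C\delta^3h}\int_{|y|\le\delta/4}\e^{2h\varphi_0}(|\cD u|^2+\vartheta^2|u|^2).
\end{split}
\end{equation}

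\emph{Step 3: Choice of the Carleman weight.} Let $\varphi=\varphi_0-|y|^2/40$. Let $w=\zeta(y)u$, where $\zeta$ is supported in $|y|<\delta$ and equals one for $|y|\le\delta/2$. Regard
\[
d\mu_0=\e^{2h\varphi}\big(|B||w||Dw|+|\nabla V||w|^2\big)dx
\]
as a measure in $y$. Let $\mu$ be the average of its translates by vectors $b$ with $|b|\le1/h$. Assume for now that $\mu_0\ne0$, and apply Lemma \ref{l:wolff} with $\mathcal C=\{|k|\le\delta^2h\}$. Fix one of the resulting pairs $(k,E)$ with $|E|<\infty$.

Because of the averaging, a slab of width $d$ has $\mu_k$-measure $O(hd)\mu_k(\R^n)$. So $E$ has width $\gtrsim1/h$ in every direction. By John's theorem, $E$ lies in a rectangular box centered at its barycenter $y_E$, with half-sides satisfying
\[
1/h\lesssim a_1\le\dots\le a_n,\qquad a_1\cdots a_n\sim|E|.
\]
Let $\Pi$ be the orthogonal projection onto the span of the first $n-1$ axes, and put
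\[
\ell=\max(K/h,2\sqrt n\,a_{n-1}),\qquad\bar y=\Pi(y-y_E)/\ell.
\]
Then $|\bar y|\le1$ on $E-b$ for $|b|\le1/h$, and
\begin{equation}\label{ellE}
(h\ell)^2\lesssim_Kh^2a_{n-1}a_n\lesssim h^n|E|.
\end{equation}
If $\ell<h^{-1/2}$, set $\chi=c_1\langle\bar y\rangle$ and $\omega=\langle\bar y\rangle^{-3}$, where $c_1=\min(1,1/(4C_n))$. In this case $h>K^2$, so that $\vartheta\le2\tau$. Otherwise set $\chi=\omega=0$. Define
\[
\psi=h\varphi+k\cdot y+\chi,\qquad v=\e^\psi w,\qquad\Gamma=\int\e^{2k\cdot y+2\chi}d\mu_0.
\]
On $\Omega$ we have $\nabla_y\psi=h(e_1+O(\delta))$. Translation by $b$ changes $k\cdot y+\chi$ by $O(1)$, and $\chi\le c_1(2+T)$ on $(1+T)E$. The tail bound in Lemma \ref{l:wolff} therefore gives
\begin{equation}\label{Gamma}
\Gamma\lesssim\int\e^{2\chi}d\mu_k\lesssim\mu_k(E)\lesssim\operatorname*{avg}_{|b|\le1/h}\int_{E-b}\cF|v|(|v|+|Dv|)\,dx.
\end{equation}

\emph{Step 4: The Carleman estimate.} We have $Sv+Tv=G:=\e^\psi[P,\zeta]u$, where
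\[
S=P-\lambda-|\nabla\psi|^2,\qquad T=2\nabla\psi\cdot D+\Delta\psi.
\]
Apply \eqref{virial} to $v$, with $a=\psi$ on $\Omega$. By the product rule we may do so with the potential $V-|\nabla\psi|^2$ and $f=Sv$. The result is
\begin{align*}
2\re\langle Sv,Tv\rangle={}&4\int\nabla^2\psi:(M+\rho\nabla\psi\otimes\nabla\psi)-\int\rho\,\Delta^2\psi\\
&+4\int\partial_k\psi\,\big(B_{jk}J_j-\tfrac12\rho\,\partial_kV\big),
\end{align*}
where $M,J,\rho$ are formed with $v$. Since $J=\e^{2\psi}\im(\bar wDw)$, the last integral is $O(\tau\Gamma)$. Put $\theta=(\partial_1\psi,\vartheta\nabla'\psi)=\tau(e_1+O(\delta))$. We have
\[
\nabla_y^2\varphi=\tfrac{19}{20}I-2e_1\otimes e_1,\qquad\nabla_y^2\chi\ge c_1\ell^{-2}\omega\Pi,\qquad|\Delta^2\psi|\lesssim(L\ell)^{-4}\omega.
\]
Thus
\begin{equation}\label{carl}
\|Sv\|^2+\|Tv\|^2+\frac{4h}{L^2}I_1+\frac{4c_1}{(L\ell)^2}I_2\le\|G\|^2+C\tau\Gamma+\frac C{(L\ell)^4}\int\omega|v|^2,
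\end{equation}
where
\begin{align*}
I_1&=\tfrac{19}{20}\|\cD v\|^2-2\|D_1v\|^2-\big(\tfrac{21}{20}+C\delta\big)\tau^2\|v\|^2,\\
I_2&=\int\omega\big(|\Pi\cD v|^2+|\Pi\theta|^2|v|^2\big).
\end{align*}

Since $|\Delta\psi|\lesssim\tau^2/K$, the definition of $T$ gives the pointwise bound
\begin{equation}\label{D1}
|D_1v|\lesssim\tau^{-1}|Tv|+\delta|\cD v|+K^{-1}\tau|v|.
\end{equation}
Next, pair $Sv$ with $v$ and with $\omega v$. Using $\lambda+|\nabla\psi|^2=1+O(\delta)$, $|\nabla\omega|\lesssim\omega$ and \eqref{Vsob}, we get
\begin{equation}\label{mass}
\|v\|^2\le(1+C\delta)\|Dv\|^2+C_\delta\|Sv\|^2,\qquad\int\omega|v|^2\lesssim\int\omega|Dv|^2+\|Sv\|^2.
\end{equation}
Also $\vartheta^2|Dv|^2\le|\cD v|^2+|D_1v|^2$. Hence, with $\mathcal R=\tau^{-2}\|Tv\|^2+\|Sv\|^2$,
\[
\vartheta^2\|v\|^2\le(1+C\delta)\|\cD v\|^2+C_\delta\mathcal R.
\]
As $\tau^2\le\frac34\vartheta^2$ and $\frac{19}{20}>\frac34\cdot\frac{21}{20}$, it follows for small $\delta$ that
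\[
I_1\ge c\big(\|\cD v\|^2+\vartheta^2\|v\|^2\big)-C_\delta\mathcal R.
\]
We also have
\[
I_2\ge c\int\omega\big(|\Pi\cD v|^2+\tau^2|v|^2\big)-C\mathcal R.
\]
If $|\Pi e_1|\ge1/2$, this holds because $|\Pi\theta|\gtrsim\tau$. Otherwise $|\cD v|\lesssim|\Pi\cD v|+|D_1v|$, and it follows from \eqref{D1} and the second part of \eqref{mass}.

Now $h/L^2\le\tau^2/K$ and $(L\ell)^{-2}\le\tau^2/K^2$. So for large $K$ the terms with $\mathcal R$, and the last term of \eqref{carl}, can be absorbed. We obtain $Q\lesssim\|G\|^2+\tau\Gamma$, where
\begin{align*}
Q={}&\|Sv\|^2+\frac h{L^2}\big(\|\cD v\|^2+\vartheta^2\|v\|^2\big)+\frac1{(L\ell)^2}\int\omega\big(|\Pi\cD v|^2+\tau^2|v|^2\big).
\end{align*}

The function $G$ is supported in $\delta/2\le|y|\le\delta$, and $|G|\lesssim_\delta L^{-1}\e^\psi(|\cD u|+\vartheta|u|)$. On $\Omega$ we have $\psi-\chi(0)=h\varphi_0-h|y|^2/40+O(\delta^3h)$. On $|y|\le\delta/4$ we have $\e^\psi\cD u=\cD v-\theta v$. Thus \eqref{contact} shows that $Q>0$ and
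\[
\|G\|^2\lesssim_\delta\e^{-\delta^2h/200}L^{-2}\big(\|\cD v\|^2+\vartheta^2\|v\|^2\big).
\]
For large $K$ this too is absorbed, and we arrive at
\begin{equation}\label{Q}
0<Q\lesssim\tau\Gamma.
\end{equation}
If $\mu_0$ were zero, the same argument with $k=0$ and $\chi=\omega=0$ would give $0<Q\le0$. So indeed $\mu_0\ne0$.

\emph{Step 5: Proof of \eqref{claim}.} Put $\ell_*=\min(\ell,h^{-1/2})$ and $\epsilon=\vartheta/(L\ell_*)\le1$. If $\chi\ne0$, let $\beta$ be a cutoff in $\bar y$ that equals one for $|\bar y|\le1$ and vanishes for $|\bar y|\ge2$. If $\chi=0$, let $\beta=1$. In both cases $\epsilon^2\|\beta v\|^2\lesssim Q$.

Take a partition of unity $\sum\beta_m(y)^2=1$ at the scale $h^{-1/2}$, and put $v_m=\beta\beta_mv$. On the support of $v_m$, the function $\lambda+|\nabla\psi|^2$ differs from a constant $\lambda_m\in[1/2,2]$ by $O(\tau/(L\ell_*))=O(\epsilon)$. Hence $f_m=(P-\lambda_m)v_m$ satisfies
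\[
f_m=\beta\beta_mSv+O(\epsilon)v_m-2\nabla(\beta\beta_m)\cdot Dv-\Delta(\beta\beta_m)v.
\]
Here
\begin{gather*}
|\nabla\beta_m\cdot Dv|\lesssim h^{1/2}L^{-1}|\cD v|,\qquad|\nabla\beta\cdot Dv|\lesssim\omega(L\ell)^{-1}|\Pi\cD v|,\\
|\Delta(\beta\beta_m)|\lesssim(L\ell_*)^{-2}\lesssim\epsilon.
\end{gather*}
It follows that $\sum\|f_m\|^2\lesssim Q$. Corollary \ref{c:apriori} and the Cauchy--Schwarz inequality now give
\[
\sum_m\big(\|v_m\|_X^2+\|f_m\|^2\big)\lesssim Q/\epsilon.
\]
On $E-b$ we have $|v|(|v|+|Dv|)\lesssim\sum|v_m|(|v_m|+|Dv_m|)$. By \eqref{Gamma} and \eqref{holder},
\[
\Gamma\lesssim\gamma(E)^{1/r}Q/\epsilon,\qquad\text{where }\gamma(E)=\operatorname*{avg}_{|b|\le1/h}\int_{(E-b)\cap\Omega}\cF^r\,dx.
\]
Comparison with \eqref{Q} yields $\gamma(E)^{1/r}\gtrsim\epsilon/\tau\ge\vartheta/(h\ell)$. The sets $E_j$ are disjoint and $r\le2$. Hence, by \eqref{ellE} and Lemma \ref{l:wolff},
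\[
\|\cF\|_{L^r(\Omega)}^2\ge\sum_j\gamma(E_j)^{2/r}\gtrsim_K\vartheta^2\sum_j\big(h^n|E_j|\big)^{-1}\gtrsim_\delta\vartheta^2.
\]
This proves \eqref{claim}.

\emph{Step 6: Choice of $R$.} We return to the original variables. Given $\eta'>0$, take $R_1$ so large that $\int_{|x|\ge R_1/2}\cF^r\le\eta'$. By the weak type $(1,1)$ bound for the maximal function in the variable $|x|$, there are arbitrarily large $R$ such that
\[
\int_{|x|\ge R_1/2,\ ||x|-R|\le d}\cF^r\lesssim\eta'd/R\qquad\text{for all }d>0.
\]
We use such an $R$ in Steps 1 and 2. If $L\ge t/4$, then $\vartheta\ge1/2$, and \eqref{claim} fails for small $\eta'$. If $L<t/4$, the formulas for $t$ and $L$ give $\tau<1$ and $|t-R|\le L$. Then $\Omega\subset\{||x|-R|\le2L\}$, and so
\[
\int_\Omega\cF^r\lesssim\eta'L/t=\eta'\vartheta^2\le\eta'\vartheta^r.
\]
This again contradicts \eqref{claim} for small $\eta'$.
\end{proof}

\section{Proof of Theorems \ref{t:KRS} and \ref{t:LAP}}\label{s:large}

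We first show that an obstruction to the resolvent estimate must decay rapidly.

\begin{lemma}\label{l:decay}
Let $u_j\in\dom(P)$, $\|u_j\|_X\le1$, $\lambda_j\to1$ and $f_j=(P-\lambda_j)u_j$. If $N_j:=N(u_j,f_j)\to0$ and $u_j\to u$ in $L^2_{\rm loc}$, then $\langle x\rangle^mu\in L^2$ for all $m$.
\end{lemma}

\begin{proof}
Define
\begin{align*}
m_j(R)&=\sup_{t\ge R}\frac1t\int_{t\le|x|\le2t}|u_j|^2\lesssim1,\\
\varepsilon(R)&=R^{-2}+\|\cF\|_{L^r(|x|\ge R)}+\|V\|_{L^{r^*}(|x|\ge R)}.
\end{align*}
Let $R$ be large, and let $\zeta$ be a cutoff that vanishes for $|x|\le2R$ and equals one for $|x|\ge3R$. Then $(P_1-\lambda_j)(\zeta u_j)-\zeta f_j$ is supported in $2R\le|x|\le3R$ and is $O(R^{-1})(|u_j|+|Du_j|)$. Corollary \ref{c:apriori} and \eqref{cacc} give
\[
\|\zeta u_j\|_X^2\lesssim m_j(R)+N_j.
\]

Choose a smooth function $\alpha$ that is constant on $[0,1/2]$, with $\alpha''>0$ on $(1/2,4)$ and $\alpha'=1$ on $[4,\infty)$. For $t\ge8R$, apply \eqref{virial} to $u_j$ with the convex function $a=t\alpha(|x|/t)$. Its derivatives are supported in $|x|\ge4R$, and $|\Delta^2a|\lesssim|x|^{-3}$. We bound the force term by applying \eqref{holder} to $\zeta u_j$ in this region, and obtain
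\[
\frac1t\int_{3t/4\le|x|\le3t}|Du_j|^2\lesssim\varepsilon(R)m_j(R)+N_j.
\]
Now test \eqref{trace} against a bump function that is supported in this annulus and equals one for $t\le|x|\le2t$. Using \eqref{Vsob} and \eqref{cacc} for the term with $V$, we get $m_j(8R)\lesssim\varepsilon(R)m_j(R)+N_j$.

Thus $m=\limsup_jm_j$ satisfies $m(8R)\lesssim\varepsilon(R)m(R)$. Since $\varepsilon(R)\to0$, the function $m$ decays faster than any power of $R$. It dominates $R^{-1}\int_{R\le|x|\le2R}|u|^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:LAP}]
Suppose first that $\lambda=\re z$ is large. By \eqref{scaling}, $\|\nabla V^\lambda\|_r\le\eta$ and $\|(dA_1)^\lambda\|_r\le\eta$. The field $(dA_2)^\lambda$ is $O(\lambda^{-1})$ and is supported in a ball of radius $O(\lambda^{1/2})$. So Corollary \ref{c:apriori} applies to $P^\lambda$ with $B_3=0$. The estimate follows from \eqref{YX}, Lemma \ref{l:transfer} and scaling.

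For the remaining, bounded, set of $z$ it suffices to bound $\|(P-z)^{-1}\|_{Y\to X}$. If this fails, there are sequences with
\[
(P-z_j)u_j=g_j,\qquad\|u_j\|_X=1,\qquad\|g_j\|_Y\to0,
\]
and with $z_j$ convergent. The limit must be real, and after a dilation we may assume that it is $1$. The operator $P_1-P$ is of first order in $D$, with coefficients in $C_c^\infty$. Hence \eqref{YX} for $P_1$ and \eqref{cacc} give
\[
1\le C\big(\|g_j\|_Y+\|u_j\|_{L^2(\cB)}\big)
\]
for a fixed ball $\cB$. By \eqref{cacc}, $u_j$ is bounded in $H^1_{\rm loc}$. So a subsequence converges in $L^2_{\rm loc}$ to some $u\ne0$ with $Pu=u$. By \eqref{Nbound}, Lemma \ref{l:decay} applies with $\lambda_j=\re z_j$. This contradicts Theorem \ref{t:unique}.

For $f$ in the dense set $L^2\cap L^{q'}$, the function $\langle(P-\lambda-\I\epsilon)^{-1}f,f\rangle$ is thus bounded as $\epsilon\to0$, locally uniformly in $\lambda>0$. Absolute continuity follows from \cite[Theorem XIII.19]{RS}.
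\end{proof}

\begin{proof}[Proof of Theorem \ref{t:KRS} in the general case]
By \eqref{trivial} and Theorem \ref{t:LAP} with $r=n/2$ and $s=2^*$, only a neighborhood of $z=0$ remains. Suppose that
\[
z_j\to0,\qquad(P_A-z_j)u_j=f_j\in L^2,\qquad\|u_j\|_{2^*}=1,\qquad\|f_j\|_{(2^*)'}\to0.
\]
We already know \eqref{main} for $P_{A_1}$. Together with \eqref{cacc}, it gives $1\le o(1)+C\|u_j\|_{L^2(\cB)}$ for a fixed ball $\cB$. As before, a subsequence converges locally to some $u\ne0$, now with $u\in L^{2^*}$ and $D^2u=0$. By Kato's inequality $|u|$ is subharmonic. A nonnegative subharmonic function in $L^{2^*}(\R^n)$ vanishes, which is a contradiction.
\end{proof}

\section{Application to complex-valued potentials}\label{s:complex}

For a complex potential $W\in L^t$ with $n/2\le t\le\infty$, we define $P_A+W$ as an $m$-sectorial form sum. Part ii) below extends the eigenvalue bound that \cite{CK} proves for electric perturbations of the Landau Hamiltonian.

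\begin{corollary}
Let $n\in\{3,4\}$.
\begin{itemize}
\item[i)] If $B\in L^{n/2}$, there is $\epsilon_0>0$ such that $P_A+W$ is similar to $P_A$ whenever $\|W\|_{n/2}<\epsilon_0$.
\item[ii)] If $B\in L^{n/2}+L^\infty$ and $a>0$, then every eigenvalue $z$ of $P_A+W$ with $|\im z|\ge a$ satisfies
\[
|\im z|^{1-\frac n{2t}}\le C\|W\|_t,
\]
where $C$ depends only on $n$, $B$ and $a$.
\end{itemize}
\end{corollary}

\begin{proof}
i) By Theorem \ref{t:KRS}, $\sup_z\||W|^{1/2}(P_A-z)^{-1}|W|^{1/2}\|_{L^2\to L^2}\le C\|W\|_{n/2}$. If this is less than one, similarity follows from Kato's theorem \cite[Theorem 1.5]{Ka}.

ii) Let $1/t=1-2/s$. Interpolating Theorem \ref{t:background} with the $L^2$ bound $|\im z|^{-1}$ gives $\|(P_A-z)^{-1}\|_{L^{s'}\to L^s}\le C|\im z|^{\frac n{2t}-1}$. An eigenfunction $u$ lies in $L^s$ and satisfies $u=-(P_A-z)^{-1}Wu$. Now apply H\"older's inequality.
\end{proof}

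\appendix

\section{Proof of Theorem \ref{t:sharp}}

i) We confine a beam to a long tube. Choose a real $U\in C_c^\infty(\R^{n-1})$ and an exponentially decaying $\phi\ne0$ with $(-\Delta+U)\phi=-\phi$. By hypothesis there is $\kappa$ with
\[
(n-1)(s/2-1)<\kappa<3r-n+1.
\]
For large $w$ put $R=w^\kappa$ and $\omega=(1+w^{-2})^{1/2}$, and let
\[
a_w(x')=\big(\omega^2+w^{-2}U(x'/w)\big)^{1/2}-\omega,\qquad A_w=\chi_1(x_1/R)\,a_w(x')\,e_1.
\]
Here $\chi_1\in C_c^\infty(\R)$ equals one on $[-1,1]$. The field of $A_w$ is $O(w^{-3})$ and is supported in a set of measure $O(Rw^{n-1})$. Hence $\|dA_w\|_r^r\lesssim w^{\kappa+n-1-3r}\to0$.

In the region $|x_1|<R$, the function $\e^{\I\omega x_1}\phi(x'/w)$ solves $P_{A_w}u=u$. Let $u_w$ be obtained by cutting it off smoothly to $|x_1|\le R$ and $|x'|\le w^2$. The second cutoff causes an exponentially small error. Therefore
\[
\frac{\|u_w\|_s}{\|(P_{A_w}-1)u_w\|_{s'}}\gtrsim R\,(Rw^{n-1})^{\frac2s-1}\to\infty.
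\]
Take a rapidly increasing sequence $w_j$, and let $A$ be the sum of widely separated translates of the $A_{w_j}$. Then $\|B\|_r\le\eta$. A uniform resolvent bound would give $\|u\|_s\le C\|(P_A-1)u\|_{s'}$ for all $u\in C_c^\infty$, and the translates of the $u_{w_j}$ violate this.

ii) We change the aspect ratio in the construction of \cite{IJ,FS}. Let
\[
g=2x_1-\sin2x_1,\qquad m=(N^2+g^2+|x'|^6)^{1/2},\qquad\psi=m^{-n}.
\]
Then $u=\psi\sin x_1\in L^2$ satisfies $(-\Delta+V)u=u$, where
\[
V=\frac{\Delta\psi}\psi+2\cot x_1\,\frac{\partial_1\psi}\psi=\frac{\Delta\psi}\psi-\frac{4ng\sin2x_1}{m^2}.
\]
Here we used $g'=4\sin^2x_1$. A derivative of $\log m$ of order $l\ge1$ in $x'$ alone is $O(m^{-l/3})$, and any derivative involving $x_1$ is $O(m^{-1})$. Hence $V=O(m^{-2/3})$ and $\nabla V=O(m^{-1})$, uniformly for large $N$. Since $m\sim N+|x_1|+|x'|^3$, we get $\|\nabla V\|_r^r\lesssim N^{p-r}$ for $r>p$. This tends to zero as $N\to\infty$. \qed

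\end{document}
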